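\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\val}{\operatorname{val}}

\title{Representation of Unity by Binary Forms with a Non-real Root}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F(x,y)$ be an irreducible integral binary form of degree $n\geq 3$ with $r$ real roots and $2s>0$ non-real roots. It is shown that if the discriminant of $F$ is large in terms of $n$, then $F(x,y)=\pm1$ has at most $r+s+1$ integer solutions up to sign. This is best possible for every such pair $(r,s)$. With no condition on the discriminant we obtain the bound $r+s+2+3\log_2 n$, and the bound $r+s+2$ when $r=0$ or $s\geq 3\log_2 n$. The proofs study multiplicative relations among the units attached to the solutions, by means of the product theorem and the $2$-adic logarithm.
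\end{abstract}
\maketitle

\section{Introduction}

Let $F(x,y)\in\Z[x,y]$ be an irreducible binary form of degree $n\geq3$ and discriminant $D$. Suppose that $F(x,1)$ has $r$ real roots and $2s$ non-real roots. We write $N(F)$ for the number of integer solutions of
\begin{equation}\label{thue}
F(x,y)=\pm1,
\end{equation}
a solution and its negative being counted once. Consider the forms
\begin{equation}\label{example}
F_T(x,y)=y^n+\prod_{i=1}^{r}(x-iTy)\prod_{i=r+1}^{r+s}(x-iTy)^2 .
\end{equation}
For large integers $T$ they are irreducible and have exactly $r$ real roots (see Section \ref{many}). They take the value $1$ at the $r+s+1$ points
$$(1,0),\ (T,1),\ (2T,1),\ \ldots,\ ((r+s)T,1).$$
We will prove that, when $s\geq1$, no form of large discriminant has more solutions.

\begin{thm}\label{main}
For every $n\geq3$ there is a number $D_0(n)$ such that, if $s\geq1$ and $|D|>D_0(n)$, then
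$$N(F)\leq r+s+1.$$
For every such pair $(r,s)$, equality holds for forms with $|D|$ arbitrarily large.
\end{thm}

The hypothesis on the discriminant can be removed at a small cost.

\begin{thm}\label{all}
Suppose that $s\geq1$, and let $D$ be arbitrary.
\begin{enumerate}
\item[(a)] We have $N(F)\leq r+s+2+3\log_2n$.
\item[(b)] If $r=0$ or $s\geq3\log_2n$, then $N(F)\leq r+s+2$.
\item[(c)] If, in the situation of \textup{(b)}, $F(1,0)F(0,1)F(1,1)$ is even, then $N(F)\leq r+s+1$.
\end{enumerate}
\end{thm}

The forms \eqref{example} show that (b) is within one of the truth and, for even $T$, that (c) is exact.

Thue proved in 1909 that $N(F)$ is finite. Bombieri and Schmidt \cite{BS} showed that $N(F)=O(n)$, with the bound $215n$ for large $n$; see also Stewart \cite{St}. For large discriminants, Evertse and Gy\H{o}ry \cite{EG} obtained $6n$ when $n>400$. Akhtari \cite{A1} obtained $11n-2$ and $11r+4s-1$, and later $9r+4s$ for $n\geq5$ \cite{A2}.

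The closest earlier work is that of Chudnovsky \cite{Ch}. From an $abc$ inequality for number fields of bounded degree he deduces $N(F)\leq2r+s+2$ for $n\geq23$ and $|D|$ large. Without that inequality he proves $N(F)\leq s+2$ when $r=0$, $n\geq 6$ and $|D|>(25/2)^{n(n-1)}$. He conjectures that $N(F)\leq2r+s+1$ whenever $n\geq4$ and $|D|$ is large \cite[Conjecture 1]{Ch}. Theorem \ref{main} was known for cubic forms, by Delone and Nagell \cite{De,Na}. It was also known for quartic forms without real roots, and for forms whose root field contains an imaginary quadratic field; see \cite{Ch} and the work of Nagell described there.

Our main results exclude totally real forms, for which we do not determine the optimal bound. We record the following by-product because, with Theorem \ref{main}, it gives Chudnovsky's conjecture in full.

\begin{prop}\label{real}
If $s=0$, $n\geq4$ and $|D|$ is large in terms of $n$, then $N(F)\leq n+4$.
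\end{prop}

No form of $abc$ is used in this paper. Theorem \ref{main} and Proposition \ref{real} are proved by a limiting argument, so that, in contrast with \cite{A1}, we give no value for $D_0(n)$. The main tool is Vojta's method \cite{Vo}, with the product theorem of Faltings \cite{Fa}. Theorem \ref{all} is proved by the $p$-adic method of Skolem \cite{Sk}.

\section{Forms with Many Solutions}\label{many}

We verify the claims made about \eqref{example}. The case $r=0$ is \cite[Proposition 1.1]{Ch}. Let $T\geq3$, and suppose that $F_T(x,1)=g_1g_2$ with $g_1,g_2\in\Z[x]$ monic and non-constant. Then $g_1(iT)=g_2(iT)=\pm1$ for $1\leq i\leq r+s$. These values are congruent modulo $T$, so they all equal one sign $\epsilon$. Hence both factors have degree at least $r+s$. This forces $r=0$ and $g_1=g_2=\Pi+\epsilon$, where $\Pi=\prod_i(x-iT)$. But $(\Pi+\epsilon)^2\neq\Pi^2+1$. So $F_T$ is irreducible.

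We have $T^{-n}F_T(TX,1)=G(X)+T^{-n}$, where $G$ has simple zeros at $1,\ldots,r$ and is non-negative near its $s$ double zeros. So $F_T$ has exactly $r$ real roots for large $T$. Exactly $s$ of the critical values of $G$ vanish. Therefore $|D|\asymp T^{n(n-1-s)}$, which tends to infinity. Finally, $F_T(1,1)$ is even when $T$ is even.

\section{Equivalent Forms and Units}

Substitutions in $GL_2(\Z)$ and a change of sign preserve $N(F)$, $D$, $r$ and $s$. So if \eqref{thue} has a solution, we may assume that
$$F(x,y)=(x-\alpha_1y)\cdots(x-\alpha_ny).$$
For $P=(x,y)$ put $u_i(P)=x-\alpha_iy$. If $P$ is a solution, then $u_1(P)$ is a unit of $\Z[\alpha_1]$. The unit group of this ring has rank $r+s-1$.

Let $h$ be the absolute logarithmic height. For solutions $P$ and $Q$ put
$$d(P,Q)=h\bigl(u_1(Q)/u_1(P)\bigr).$$
This is unchanged on passing to an equivalent form.

\begin{lemma}\label{reduce}
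Let $P,Q$ be distinct solutions. Then $\log|D|\ll_n1+d(P,Q)$. Moreover, after passing to a suitable equivalent monic form, the roots $\alpha_i$ and the coordinates of $P$ and $Q$ have heights $\ll_n1+d(P,Q)$.
\end{lemma}

\begin{proof}
Arrange that $P=(1,0)$ and $Q=(x,y)$ with $0\leq x<y$. The numbers $\eta_i=x-\alpha_iy$ have height $d(P,Q)$, and $\prod_{i<j}(\eta_i-\eta_j)^2=y^{n(n-1)}D$. This bounds $D$, $y$ and $x$, and then the height of $\alpha_i=(x-\eta_i)/y$.
\end{proof}

\section{Heights}\label{heights}

A sum $\sum_v$ runs over the places of a number field $\mathbb K$ containing the numbers in question, with weights $[\mathbb K_v:\Q_v]/[\mathbb K:\Q]$. The height of a finite family $(a_i)$ is $\sum_v\log\max(1,\max_i|a_i|_v)$. The height of a polynomial is that of its family of coefficients. A root of a non-zero polynomial $R$ in one variable has height at most $h(R)+\log2$.

We need Siegel's lemma in the following form; see \cite[Theorem 2.9.19]{BG}.

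\begin{lemma}\label{siegel}
Consider $M$ homogeneous linear equations in $U\geq2M[\mathbb K:\Q]$ unknowns, whose coefficients lie in $\mathbb K$ and form a family of height $h_0$. There is a non-zero solution in rational integers of height $O(h_0+\log U)$, with an absolute implied constant.
\end{lemma}

Let $\mathbf X_1,\ldots,\mathbf X_L$ be blocks of variables and $d_1,\ldots,d_L$ positive integers. The \emph{weight} of a multi-index $\tau=(\tau_1,\ldots,\tau_L)$ is $\sum_l|\tau_l|/d_l$. The \emph{index} of a polynomial at $\mathbf x=(\mathbf x_1,\ldots,\mathbf x_L)$ is the least weight of a term in its Taylor expansion at $\mathbf x$.

\begin{prop}[Faltings \cite{Fa}, Evertse \cite{Ev}]\label{product}
Given the sizes of the blocks and $\epsilon>0$, there is a constant $C$ with the following property. Suppose that $d_l\geq Cd_{l+1}$ for $l<L$. Let $R\neq0$ have coefficients in $\mathbb K$, degree at most $d_l$ in $\mathbf X_l$, and index at least $\epsilon$ at an algebraic point $\mathbf x$. Then for some $l$ there is a non-zero $Q\in\mathbb K[\mathbf X_l]$ with
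$$Q(\mathbf x_l)=0,\qquad \deg Q\leq C,\qquad d_l\,h(Q)\leq C\,(h(R)+d_1).$$
\end{prop}

The theorem is usually stated with a proper product subvariety through $\mathbf x$, whose degree, height and degree of field of definition are bounded. One obtains $Q$ from the Chow form of a proper factor, by specializing and taking a norm to $\mathbb K$. The case $L=1$ follows from the case $L=2$, applied to a fixed power of $R$, with a dummy variable evaluated at a very large integer.

Next let $K$ be a function field of dimension $g\geq1$ over an algebraically closed field of characteristic zero, and let $f_1,\ldots,f_M\in K^*$. By a \emph{corner} we mean a smooth point of a model of $K$, with local parameters $\mathbf t$, at which each $f_\mu$ is a unit times a monomial $\mathbf t^{w(f_\mu)}$, with $w(f_\mu)\in\Z^g$. For a set $J$ of $g$ indices put $d\log f_J=\bigwedge_{\mu\in J}df_\mu/f_\mu$, and let $\mathcal L$ be the $\Q$-span of these forms. The residue at a corner is a linear form on $\mathcal L$. It takes $d\log f_J$ to $\det(w(f_\mu))_{\mu\in J}$.

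\begin{lemma}\label{residues}
The residues at corners span the dual of $\mathcal L$.
\end{lemma}

\begin{proof}
We may work over $\mathbb C$. Take a smooth projective model on which the zeros and poles of the $f_\mu$ lie in a simple normal crossings divisor, with complement $U$. We use the mixed Hodge structure on $H^g(U)$ \cite[\S3.2]{Dl}. A form $\omega\in\mathcal L$ is logarithmic and has periods in $(2\pi i)^g\Q$, so its class lies in $F^g\cap\overline{F^g}$. If its residues at all $g$-fold crossings vanish, the class also lies in $W_{2g-1}$, and is therefore zero. Logarithmic forms inject into cohomology, so $\omega=0$.
\end{proof}

To compare orders of magnitude we fix a non-principal ultrafilter on the positive integers. Sequences are identified when they agree for almost all indices, that is, on a set in the ultrafilter. The symbols $\lim$, $O$, $o$ and $\asymp$ refer to the ultrafilter, and the index is suppressed.

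Let $\Omega$ be the field of sequences of complex algebraic numbers of bounded degree. A \emph{scale} is a sequence of positive real numbers $H\to\infty$. We put
$$\Omega_H=\{x\in\Omega:h(x)=O(H)\},\qquad \Omega_H^0=\{x\in\Omega:h(x)=o(H)\}.$$
These are algebraically closed fields. The elements $\lfloor tH\rfloor$, $t\in\R$, of $\Omega_H^0$ are distinct. Hence there is a field embedding $\iota:\R\to\Omega_H^0$.

\section{Steps of the Proofs}

Since the unit rank is $r+s-1$, a surplus of solutions produces multiplicative relations among the units $u_1(P)$. Both proofs bound the number of independent relations.

For Theorem \ref{all} we sort the solutions into their three classes modulo $2$. The $2$-adic logarithm turns a suitable relation into a non-zero polynomial over $\mathbb F_2$ that is divisible by $F(X,1)$ and has degree not much above $r+s$. This is done in Section \ref{two}, which is independent of the later sections.

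For Theorem \ref{main} we take a sequence of forms with $|D|\to\infty$. In Section \ref{deriv} we show that approximate multiplicative relations among numbers of growing height are annihilated by a non-zero derivation. In Section \ref{layers} we attach to each solution a vector in a real space of dimension $r+s$. In Section \ref{relations} we prove that any $n+1$ of these vectors satisfy at most one linear relation. The main point is that two relations give a differential on the projective line with at most $n+1$ poles and at least $n$ zeros, which must vanish. The theorem follows because $r+s+2\leq n+1$ when $s\geq1$.

\section{Solutions Modulo $2$}\label{two}

Let $F$ be monic, write $\alpha=\alpha_1$ and $u=u_1$, and put $\mathcal O=\Z[\alpha]\otimes\Z_2$. In this section $v$ is the $2$-adic valuation.

Let $\mathcal C$ be the set of classes modulo $2$ that contain a solution. Then $|\mathcal C|\leq3$, and $|\mathcal C|\leq2$ under the hypothesis of (c). For each $c\in\mathcal C$ fix a solution $P_c$ in $c$, complete it to a basis $P_c,P_c'$ of $\Z^2$, and put
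$$Z_c=u(P_c')/u(P_c)\in\Z[\alpha].$$
A solution in $c$ has the shape $P=aP_c+bP_c'$, with $a$ odd and $b$ even. Thus
\begin{equation}\label{eps}
\varepsilon(P):=u(P)/u(P_c)=a(1-t_PZ_c),\qquad t_P=-b/a\in2\Z_2 .
\end{equation}
Distinct solutions in $c$ have distinct $t_P$. The unit $\varepsilon(P)$ lies in $1+2\mathcal O$, and
\begin{equation}\label{log}
\log\varepsilon(P)=\log a-\sum_{j\geq1}\frac{t_P^j}{j}Z_c^j .
\end{equation}

\begin{lemma}\label{indep}
Let $e_c\geq0$ be integers with $\sum_ce_c<n$. Then $1$ and the elements $Z_c^j$ $(c\in\mathcal C,\ 1\leq j\leq e_c)$ are linearly independent in $\mathcal O/2\mathcal O$.
\end{lemma}

\begin{proof}
Write $P_c=(x_c,y_c)$ and $P_c'=(x_c',y_c')$. Over $\mathbb F_2$, the functions $(x_c'-Xy_c')/(x_c-Xy_c)$ have degree one and distinct poles. So a non-trivial combination of $1$ and their powers is a non-zero rational function. Multiplying it by $\prod_c(x_c-Xy_c)^{e_c}$ gives a non-zero polynomial of degree less than $n$. This is non-zero in $\mathcal O/2\mathcal O=\mathbb F_2[X]/(F(X,1))$.
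\end{proof}

Since $v(e)\leq e/2$, for positive integers $e$ and $\mu$ we have
\begin{equation}\label{elem}
e-v(e)\leq\mu\quad\Longrightarrow\quad e\leq2\mu\ \text{ and }\ e\leq\mu+\log_2(2\mu).
\end{equation}

\begin{proof}[Proof of Theorem \ref{all}(a)]
Consider the $\Z_2$-linear maps $\ell:\mathcal O\to\Z_2$ that vanish at $1$ and at every $\log\varepsilon(P)$. They form a saturated module of rank at least $n-1-(r+s-1)=s$. So their common kernel in $\mathcal O/2\mathcal O$ has dimension at most $r+s$.

Let $j_c$ be the least $j\geq1$ such that $\ell(Z_c^j)$ is odd for one of these maps. The common kernel contains $1$ and every $Z_c^j$ with $j<j_c$. As $r+s<n$, Lemma \ref{indep} shows that the $j_c$ are finite and that
$$\sum_c(j_c-1)\leq r+s-1 .$$

Following an idea of Stoll \cite{Sto}, we choose a separate $\ell$ for each class, namely one with $\ell(Z_c^{j_c})$ odd. By \eqref{log}, the series
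$$\sum_{j\geq1}\ell(Z_c^j)\frac{2^j}{j}\,t^j$$
vanishes at $t=t_P/2$ for every solution $P$ in $c$. By Strassmann's theorem it has at most $e$ zeros in $\Z_2$, where $e$ is the last index at which the coefficient has least valuation. Comparison with the coefficient of index $j_c$ gives $e-v(e)\leq j_c$. So $c$ contains at most $j_c+\log_2(2j_c)$ solutions.

Put $j_c=1$ for classes without solutions. The three numbers $j_c$ have sum at most $r+s+2\leq n+1$. Hence $\prod_c2j_c\leq(2(n+1)/3)^3\leq n^3$, and (a) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}(b) and (c)]
We show that $N(F)<r+s+|\mathcal C|$. Otherwise we can choose $r+s$ solutions other than the $P_c$. Let $\mu_c$ of them lie in $c$. There are integers $k_P$, with greatest common divisor $1$, such that the product $\zeta=\prod\varepsilon(P)^{k_P}$ over the chosen solutions is a root of unity. By \eqref{log},
\begin{equation}\label{series}
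\sum_c\sum_{j\geq1}\frac{p_{c,j}}{j}Z_c^j\in\Q_2,\qquad\text{where } p_{c,j}=\sum_{P\in c}k_Pt_P^j .
\end{equation}
By Vandermonde's determinant, not all $p_{c,j}$ vanish. Let $e_c$ be the last $j$ at which $v(p_{c,j}/j)$ is least, with $e_c=0$ if $p_{c,j}=0$ for all $j$. Divide the relation \eqref{series} by a coefficient of least valuation, the constant term included, and reduce modulo $2$. Lemma \ref{indep} gives
\begin{equation}\label{sume}
\sum_ce_c\geq n=s+\sum_c\mu_c .
\end{equation}

Suppose that $e=e_c>0$. The sequence $p_{c,j}/2^j$ satisfies the linear recurrence with characteristic polynomial $\prod_{P\in c}(X-t_P/2)$, which lies in $\Z_2[X]$ and has degree $\mu_c$. So $v(p_{c,e})-e\geq v(p_{c,i})-i$ for some $1\leq i\leq\mu_c$. Also $v(p_{c,e}/e)\leq v(p_{c,i}/i)$. Therefore
\begin{equation}\label{ec}
e_c-v(e_c)\leq i-v(i)\leq\mu_c .
\end{equation}
Now \eqref{elem} and \eqref{sume} give $2^s\leq\prod_{\mu_c>0}2\mu_c<n^3$. This settles the case $s\geq3\log_2n$.

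Let $r=0$. Then $n=2\sum\mu_c$, so \eqref{elem} and \eqref{sume} force $e_c=2\mu_c$ for all $c$. If $\mu_c>0$, equality must hold throughout \eqref{ec}. Thus $\mu_c$ is odd and $v(2\mu_c)=\mu_c$, that is, $\mu_c=1$. Since $e_c=2$, the chosen solution $P$ in $c$ has $v(t_P)=1$. Writing $k_c$ for its exponent, we obtain from \eqref{eps}
$$\zeta\equiv\pm\Bigl(1+2\sum_{\mu_c=1}k_cZ_c\Bigr)\pmod{4\mathcal O}.$$
A root of unity congruent to $1$ modulo $2$ is $\pm1$. So $\sum k_cZ_c$ is $0$ or $1$ modulo $2$. This sum has $s<n$ terms, so Lemma \ref{indep} shows that all $k_c$ are even. This is a contradiction.
\end{proof}

\section{Multiplicative Relations and Derivations}\label{deriv}

Let $H_1,\ldots,H_L$ be scales with $H_l=o(H_{l+1})$. Put $k_l=\Omega^0_{H_l}$, and fix an embedding $\iota:\R\to k_1$. Let $f_1,\ldots,f_M$ be non-zero elements of $\Omega$, each assigned a \emph{level} $l(\mu)$ such that $h(f_\mu)=O(H_{l(\mu)})$. Let $K_l$ be the field generated over $k_l$ by the $f_\mu$ of level $l$. We call $\gamma\in\R^M$ a \emph{null vector} if
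$$\lim\ \sum_v\Bigl|\sum_\mu\frac{\gamma_\mu}{H_{l(\mu)}}\log|f_\mu|_v\Bigr|=0 .$$

The next result is a qualitative relative of R\'emond's generalized Vojta inequality \cite{Re}. For a single scale it is close to the bounded height theorems of Bombieri, Masser and Zannier \cite{BMZ} and of Habegger \cite{Ha}. We prove it in the form we need.

\begin{prop}\label{principle}
Suppose that $K_l\neq k_l$ for some $l$. Then there are $k_l$-derivations $\delta_l:K_l\to\Omega$, not all zero, such that every null vector $\gamma$ satisfies
\begin{equation}\label{kill}
\sum_\mu\iota(\gamma_\mu)\,\frac{\delta_{l(\mu)}f_\mu}{f_\mu}=0 .
\end{equation}
\end{prop}

\begin{proof}
Levels with $K_l=k_l$ affect neither the null condition nor \eqref{kill}, and we discard them. Choose a transcendence basis $\mathbf x_l$ of $K_l/k_l$, with $g_l$ elements, and put $g=\sum g_l$. The tuples $(\delta_l)$ form an $\Omega$-space of dimension $g$. Suppose that the proposition fails. Then there are null vectors $\gamma^{(1)},\ldots,\gamma^{(g)}$ for which the equations \eqref{kill} are linearly independent.

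\medskip
\emph{Step 1: choice of corners.} Order the $f_\mu$ by level. By the Cauchy--Binet formula,
$$\sum_J\iota(\det\gamma_J)\prod_l\frac{d\log f_{J_l}}{d\mathbf x_l}\neq0 .$$
Here $J=\bigcup J_l$, where $J_l$ consists of $g_l$ indices of level $l$, and $\gamma_J=(\gamma^{(j)}_\mu)_{j\leq g,\,\mu\in J}$. Let $\mathcal L_l$ be the space of Lemma \ref{residues} for $K_l/k_l$. It follows that
$$\sum_J\det\gamma_J\otimes d\log f_{J_1}\otimes\cdots\otimes d\log f_{J_L}$$
is non-zero in $\R\otimes_\Q\mathcal L_1\otimes_\Q\cdots\otimes_\Q\mathcal L_L$. By that lemma we can choose a corner for each $K_l$ so that the product of the residues does not kill this tensor. Regard $w(f_\mu)$ as a vector in $\Z^g=\bigoplus\Z^{g_l}$. By Cauchy--Binet again, the vectors
\begin{equation}\label{basis}
\sum_\mu\gamma_\mu^{(j)}w(f_\mu)\qquad(1\leq j\leq g)
\end{equation}
form a basis of $\R^g$.

Write $K_l=k_l(\mathbf x_l,\theta_l)$, where $\theta_l$ is integral over $k_l[\mathbf x_l]$, with minimal polynomial $G_l(\mathbf X_l,Y_l)$. For $\mu$ of level $l$ write
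$$f_\mu^{\pm1}=A_\mu^\pm(\mathbf x_l,\theta_l)/B_l(\mathbf x_l).$$
The polynomials $G_l$, $A_\mu^\pm$, $B_l$ have bounded degree and height $o(H_l)$.

For almost every term of our sequences, $G_l=0$ is an irreducible hypersurface $V_l$ over $\overline\Q$, and the above quotients define rational functions $\tilde f_\mu^{\pm1}$ on it. The point $\xi_l=(\mathbf x_l,\theta_l)$ of $V_l$ has height $O(H_l)$, and $B_l\,\partial G_l/\partial Y_l$ does not vanish there. A corner is described by finitely many polynomial equations and inequations. So almost every $V_l$ has a corner with the same exponents $w(f_\mu)$. Put $V=\prod V_l$ and $\xi=(\xi_l)$.

\medskip
\emph{Step 2: many monomials of small height.} Put
$$\Theta=H_L^2,\qquad d_l=\lfloor\Theta/H_l\rfloor,\qquad\Delta=\prod_ld_l^{g_l}.$$
Then $d_L\to\infty$, $d_{l+1}=o(d_l)$ and $d_1+H_L=o(\Theta)$. For $t\in[0,1]^g$ consider the monomial $\prod\tilde f_\mu^{a_\mu}$ with
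$$a_\mu=\Bigl\lfloor\frac{\Theta}{H_{l(\mu)}}\sum_jt_j\gamma_\mu^{(j)}\Bigr\rfloor=O(d_{l(\mu)}).$$
Since \eqref{basis} is a basis, the exponents $\sum a_\mu w(f_\mu)$ come within a bounded distance of every point of a parallelepiped of volume $\asymp\Delta$. Monomials with distinct exponents at the corner are linearly independent on $V$. We thus obtain a set $\mathcal M$ of $\gg\Delta$ linearly independent monomials. Because the $\gamma^{(j)}$ are null,
\begin{equation}\label{smallvalues}
\sum_v\max_{\psi\in\mathcal M}\bigl|\log|\psi(\xi)|_v\bigr|=o(\Theta)+O(H_L)=o(\Theta).
\end{equation}

\medskip
\emph{Step 3: an auxiliary identity.} Let $x$ be a coordinate of $\mathbf x_1$, and $X$ the corresponding variable. Fix a large integer $U$ and put $b=\lfloor d_1/U\rfloor$. We look for integral linear combinations $q_0,\ldots,q_U$ of $\mathcal M$, not all zero, with
\begin{equation}\label{aux}
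\sum_{j=0}^Uq_jX^{jb}=0\quad\text{on }V .
\end{equation}
Clear denominators by a factor $B=\prod B_l^{Cd_l}$, with $C$ a fixed integer. The ring $\overline\Q[V_l]$ is free over $\overline\Q[\mathbf X_l]$, with a basis of powers of $Y_l$. Multiplication by $A_\mu^\pm$ or $B_l$ is given by a matrix of polynomials of bounded degree and height $o(H_l)$. So the coordinates of the functions $B\psi X^{jb}$ are polynomials of degree $O(d_l)$ in $\mathbf X_l$, uniformly in $U$. Their coefficients together have height $\sum_ld_l\cdot o(H_l)=o(\Theta)$.

Thus \eqref{aux} is a system of $O(\Delta)$ equations, over a number field of bounded degree, in $\gg U\Delta$ unknowns. For $U$ large enough, Lemma \ref{siegel} gives a non-zero solution of height $o(\Theta)$.

\medskip
\emph{Step 4: the index at $\xi$.} Choose $j$ with $q_j\neq0$, and let $R$ be the norm of $Bq_j$ to $\overline\Q[\mathbf X_1,\ldots,\mathbf X_L]$. This polynomial is non-zero, has degree $O(d_l)$ in $\mathbf X_l$, and has height $o(\Theta)$. Its index at $\mathbf x=(\mathbf x_l)$ tends to zero. Indeed, otherwise Proposition \ref{product} gives, for some $l$, a non-zero polynomial vanishing at $\mathbf x_l$, of bounded degree and of height $o(\Theta)/d_l=o(H_l)$. Its coefficients lie in $k_l$, which contradicts the algebraic independence of $\mathbf x_l$.

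The functions $\mathbf T=\mathbf X-\mathbf x$ are local parameters at $\xi$, and $q_j$ divides $R$ in the local ring. Let $q_{j,\tau}$ be the coefficient of $\mathbf T^\tau$ in $q_j$. Choose $\tau$ of least weight such that $q_{0,\tau},\ldots,q_{U,\tau}$ are not all zero. Then $|\tau_l|=o(d_l)$ for all $l$, and \eqref{aux} gives
\begin{equation}\label{root}
\sum_{j=0}^Uq_{j,\tau}\,x^{jb}=0 .
\end{equation}

\medskip
\emph{Step 5: the height of $x$.} The function $y=Y_l-\theta_l$ satisfies an equation $y=\Phi(\mathbf T_l,y)$. Here $\Phi$ is a polynomial of bounded degree and height $O(H_l)$, and both $\Phi$ and $\partial\Phi/\partial y$ vanish at the origin. Solve this equation recursively, with a majorant series at the archimedean places. This gives the usual Eisenstein estimate: there are $\rho_{l,v}\geq1$, with $\sum_v\log\rho_{l,v}=O(H_l)$, such that the coefficient of $\mathbf T_l^\sigma$ in $y$ is at most $\rho_{l,v}^{|\sigma|}$ in $v$-adic absolute value. After enlarging the $\rho_{l,v}$, the same holds for the series $(\tilde f_\mu/f_\mu)^{\pm1}$ of level $l$, which have constant term $1$.

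For $\psi\in\mathcal M$, the series $\psi/\psi(\xi)$ is a product of $O(d_1)$ such series. Its coefficient of $\mathbf T^\tau$ is therefore a sum of $e^{O(d_1)}$ terms, each bounded at $v$ by $\prod_l\rho_{l,v}^{|\tau_l|}$. By \eqref{smallvalues}, the family $(q_{j,\tau})_j$ has height
$$o(\Theta)+O(d_1)+O\Bigl(\sum_l|\tau_l|H_l\Bigr)=o(\Theta).$$
Now \eqref{root} gives $b\,h(x)=o(\Theta)$, so $h(x)=o(H_1)$. This is impossible, since $x\notin k_1$.
\end{proof}

\section{Layers of Solutions}\label{layers}

From now on we consider a sequence of forms with fixed $r$ and $s$ and with $|D|\to\infty$. We allow $s=0$. Each form is given with $N\geq2$ distinct solutions $P_a=(x_a,y_a)$, where $N$ is fixed. The roots are numbered so that complex conjugation acts in a fixed way. Put
$$m=\min_{a\neq b}d(P_a,P_b).$$
By Lemma \ref{reduce}, $m$ is a scale, and we may assume that $F$ is monic with roots of height $O(m)$. Put $u_{ia}=u_i(P_a)$.

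To avoid the point at infinity, apply the map $X\mapsto1/(X-X_0)$, where $X_0$ is a bounded integer different from every $x_a/y_a$. Let $z_a$ be the image of $x_a/y_a$. From now on $\alpha_i$ denotes the image of the $i$th root. Then
\begin{equation}\label{factor}
u_{ia}=b_ic_a(\alpha_i-z_a),\qquad h(\alpha_i)+h(b_i)=O(m),
\end{equation}
where $b_i=1/\alpha_i$ and $c_a=x_a-X_0y_a$.

Sort the solutions into layers by the order of magnitude of $m+h(z_a)$. Choose scales $m_a\asymp m+h(z_a)$ that are equal within each layer. We call $a$ \emph{small} if $h(z_a)=O(m)$, and then take $m_a=m$. Otherwise we call $a$ \emph{large}. Put
$$\phi_a=\lim\frac1{m_a}\bigl(\log|u_{1a}|,\ldots,\log|u_{na}|\bigr),\qquad \mathbf v_a=(\epsilon_a,\phi_a),$$
where $\epsilon_a=1$ for small $a$ and $\epsilon_a=0$ for large $a$. The coordinates of $\phi_a$ have sum zero and agree at conjugate roots. So the $\mathbf v_a$ lie in a real vector space of dimension $r+s$.

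\medskip
\textbf{Definition.} A \emph{relation} is a vector $\kappa\in\R^N$ with $\sum_a\kappa_a\mathbf v_a=0$.
\medskip

For every relation $\kappa$ and all $i,j$ we have
\begin{equation}\label{null}
\lim\ \sum_v\Bigl|\sum_a\frac{\kappa_a}{m_a}\log\Bigl|\frac{\alpha_i-z_a}{\alpha_j-z_a}\Bigr|_v\Bigr|=0 .
\end{equation}
Indeed, the quotient equals $(b_j/b_i)(u_{ia}/u_{ja})$. The factor $b_j/b_i$ contributes $o(1)$, because $\sum\kappa_a/m_a=o(1/m)$. The units contribute only at archimedean places, where we use $\sum\kappa_a\phi_a=0$.

Put $E=\Omega_m$ and $k=\Omega_m^0$, and fix $\iota:\R\to k$. Real numbers that occur in algebraic expressions over $\Omega$ are read through $\iota$.

\begin{lemma}\label{large}
A non-zero relation supported on large indices has at least $n$ non-zero entries. There are at most $n$ large indices.
\end{lemma}

\begin{proof}
Let $\kappa$ be such a relation. Apply Proposition \ref{principle} to the numbers $\alpha_i-z_b$, with $\kappa_b\neq0$, at the scales $m_b$. At these scales the $\alpha_i$ are constants and $z_b$ is not. By \eqref{null}, there are $\delta z_b\in\Omega$, not all zero, such that $\sum_b\kappa_b\,\delta z_b/(X-z_b)$ takes the same value at all $\alpha_i$. This function is non-constant, so it has at least $n$ poles.

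Let $b$ be large, and let $\alpha_j$ be the root nearest to $z_b$. For $i\neq j$ we have $|z_b-\alpha_i|\geq|\alpha_i-\alpha_j|/2$, and the distances between roots are $e^{O(m)}$. By \eqref{factor}, $\log|u_{ib}/u_{i'b}|=O(m)$ for $i,i'\neq j$. So $\mathbf v_b$ lies on a line through the origin that depends only on $j$. Two large indices with the same $j$ would give a non-zero relation with at most two non-zero entries. This is impossible, as $n\geq3$.
\end{proof}

\section{Relations Among $n+1$ Solutions}\label{relations}

\begin{prop}\label{one}
Let $I$ be a set of at most $n+1$ indices. The space $\mathcal R$ of relations supported on $I$ has dimension at most one.
\end{prop}

Suppose that $\dim\mathcal R\geq2$. We first note that no non-zero element of $\mathcal R$ is supported on large indices. Otherwise, by Lemma \ref{large}, $I$ contains exactly $n$ large indices and at most one small index. The small entries of a relation have sum zero, so all of $\mathcal R$ is supported on these $n$ indices. Then some non-zero element has smaller support, contrary to Lemma \ref{large}.

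It follows that independent elements $\kappa\in\mathcal R$ give $E$-linearly independent differentials
$$\omega_\kappa=\sum_{a\text{ small}}\frac{\kappa_a\,dX}{X-z_a}.$$
These are regular at infinity. Let $S$ and $S'$ be the sets of small and of large indices that occur in the support of some element of $\mathcal R$.

Choose $\pi\in E(X)$, of the largest possible degree $e$, such that every $\omega_\kappa$ is the pull-back of a differential $\eta_\kappa=A_\kappa(Y)\,dY$ under $Y=\pi(X)$. The choice $\pi=X$ is admissible, and $e$ is bounded by the degree of a non-constant quotient $\omega_\kappa/\omega_\lambda$.

The $\eta_\kappa$ have only simple poles. Let $w_1,\ldots,w_q$ be all these poles. Then $q\geq3$, and their full preimage is $\{z_a:a\in S\}$. Put $\beta_i=\pi(\alpha_i)$, which differs from every $w_c$. After a M\"obius transformation of $Y$, we may assume that $w_1,w_2,w_3\in\Q$ and that all $w_c$ and $\beta_i$ are finite. If $e_a$ is the ramification index of $\pi$ at $z_a$, then
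\begin{equation}\label{pull}
A_\kappa(Y)=\sum_c\frac{\bar\kappa_c}{Y-w_c},\qquad\sum_c\bar\kappa_c=0,\qquad\kappa_a=e_a\bar\kappa_c\ \text{ when }\pi(z_a)=w_c .
\end{equation}
In particular, $\dim\mathcal R\leq q-1$.

\begin{lemma}\label{const}
The set $S'$ is empty, and all $w_c$ and $\beta_i$ lie in $k$.
\end{lemma}

\begin{proof}
Suppose not. The numerator of $\pi(X)-w_c$ is a constant multiple of $\prod_{\pi(z_a)=w_c}(X-z_a)^{e_a}$, and its denominator does not depend on $c$. So by \eqref{pull}, the small terms of the inner sum in \eqref{null} add up to
$$\sum_c\frac{\bar\kappa_c}{m}\log\Bigl|\frac{\beta_i-w_c}{\beta_j-w_c}\Bigr|_v .$$
Apply Proposition \ref{principle} to the numbers $\beta_i-w_c$ at the scale $m$, and the numbers $\alpha_i-z_b$, $b\in S'$, at the scales $m_b$. Write $\delta$ for each of the resulting derivations. The values $\delta\beta_i$, $\delta w_c$, $\delta z_b$ are not all zero. For every $\kappa\in\mathcal R$ there is $C_\kappa\in\Omega$, independent of $i$, with
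\begin{equation}\label{tangent}
\sum_c\bar\kappa_c\frac{\delta\beta_i-\delta w_c}{\beta_i-w_c}-\sum_{b\in S'}\frac{\kappa_b\,\delta z_b}{\alpha_i-z_b}=C_\kappa\qquad(1\leq i\leq n).
\end{equation}
Put
$$B_\kappa(Y)=C_\kappa+\sum_c\frac{\bar\kappa_c\,\delta w_c}{Y-w_c},\qquad G_\kappa(X)=B_\kappa(\pi(X))+\sum_{b\in S'}\frac{\kappa_b\,\delta z_b}{X-z_b}.$$
Then \eqref{tangent} reads $G_\kappa(\alpha_i)=A_\kappa(\beta_i)\,\delta\beta_i$. So for $\kappa,\lambda\in\mathcal R$ the differential
$$W=G_\kappa\,\omega_\lambda-G_\lambda\,\omega_\kappa$$
vanishes at $\alpha_1,\ldots,\alpha_n$. The double poles of $B_\kappa\eta_\lambda-B_\lambda\eta_\kappa$ cancel, and simple poles of differentials pull back to simple poles. Hence $W$ has at most simple poles, all among the $z_a$ with $a\in I$. A non-zero differential on the projective line with at most $n+1$ poles has at most $n-1$ zeros. Therefore $W=0$.

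Let $b\in S'$, and take $\kappa,\lambda$ independent with $\kappa_b\neq0$. The residue of $W$ at $z_b$ is $\delta z_b$ times the value at $z_b$ of $\omega_{\kappa_b\lambda-\lambda_b\kappa}/dX$. This is a non-zero function in $E(X)$, and $z_b\notin E$. So $\delta z_b=0$.

Thus $\delta$ is non-zero on the field generated over $k$ by the $\beta_i$ and $w_c$, and the equations \eqref{tangent} now have coefficients in $E$. Composing with a suitable $E$-linear map $\Omega\to E$, we may assume that $\delta$ takes values in $E$ and that $C_\kappa\in E$. Extend $\delta$ to a $k$-derivation of $E$. Since $W=0$, the quotient $B_\kappa/A_\kappa$ is the same for all $\kappa\neq0$. Extend $\delta$ to $E(Y)$ by putting $\delta Y=B_\kappa/A_\kappa$. Then
$$\sum_c\bar\kappa_c\frac{\delta(Y-w_c)}{Y-w_c}=C_\kappa .$$
Let $\delta$ act on the differentials of $E(Y)/E$ by $\delta(f\,dg)=\delta f\,dg+f\,d(\delta g)$. The last identity gives $\delta\eta_\kappa=dC_\kappa=0$.

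Let $\Gamma$ be the kernel of $\delta$ on $E(Y)$, and put $\Gamma_0=\Gamma\cap E$, an algebraically closed field. For independent $\kappa,\lambda$, the function $\rho=\eta_\kappa/\eta_\lambda$ lies in $\Gamma\setminus E$, and every $\eta_\kappa$ lies in $\Gamma\,d\rho$. So all $\eta_\kappa$ come from the subfield $E\Gamma$. By L\"uroth's theorem and the maximality of $e$, we have $E\Gamma=E(Y)$.

The fields $E$ and $\Gamma$ are linearly disjoint over $\Gamma_0$ \cite[Chapter II, \S1]{Ko}. Hence $\Gamma/\Gamma_0$ is a function field of genus zero. So $\Gamma=\Gamma_0(Y')$, where $Y'$ is a M\"obius transform of $Y$. Since $\eta_\kappa/dY'\in\Gamma$, the poles $w_c$ have their $Y'$-coordinates in $\mathbb P^1(\Gamma_0)$. Three of their $Y$-coordinates are rational, so the M\"obius transformation is defined over $\Gamma_0$.

It follows that $\delta Y=0$, $\delta w_c=0$ and $C_\kappa=0$. Now \eqref{tangent} says that $A_\kappa(\beta_i)\,\delta\beta_i=0$. For $\kappa\neq0$ the finite zeros of $A_\kappa$ lie in $\Gamma_0$, so $\delta\beta_i=0$ in either case. All the derivations therefore vanish, a contradiction.
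\end{proof}

\begin{lemma}\label{unram}
The map $\pi$ has no branch points other than $w_1,\ldots,w_q$.
\end{lemma}

\begin{proof}
Using the complex absolute value, put $\val(x)=-\lim m^{-1}\log|x|$ for $x\in E^*$. This is a real non-archimedean valuation of $E$, trivial on $k$. Give $E(Y)$ the Gauss valuation, and let $\val_1,\ldots,\val_p$ be its extensions to $E(X)$. We have $p\leq e$. We claim that every $\kappa\in\R^S$ with sum zero satisfies
\begin{equation}\label{max}
\sum_a\kappa_a\val(\alpha_i-z_a)\geq\min_{1\leq t\leq p}\sum_a\kappa_a\val_t(X-z_a)\qquad(1\leq i\leq n).
\end{equation}

By continuity and homogeneity we may assume that $\kappa$ is integral. Put $\Psi=\prod(X-z_a)^{\kappa_a}$, and let $\mu$ be the right side of \eqref{max}. Let $Z^e+\sigma_1Z^{e-1}+\cdots+\sigma_e$ be the characteristic polynomial of $\Psi$ over $E(Y)$. Then $\sigma_j$ has Gauss valuation at least $j\mu$, and its poles are among the $w_c$. Since $\beta_i$ and the $w_c$ are distinct elements of $k$, we get $\val\sigma_j(\beta_i)\geq j\mu$. The number $\Psi(\alpha_i)$ is a root of the specialized polynomial, so its valuation is at least $\mu$. This proves \eqref{max}.

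Suppose that the $p$ linear forms on the right of \eqref{max} agree at $\kappa$. Applying \eqref{max} to $\pm\kappa$, we see that the left side is independent of $i$. By \eqref{factor}, the coordinates of $\sum\kappa_a\phi_a$ are then equal. Their sum is zero, so $\kappa\in\mathcal R$. Hence
$$q-1\geq\dim\mathcal R\geq|S|-1-(p-1)\geq|S|-e .$$
By the Riemann--Hurwitz formula, $|S|=(q-2)e+2+R$, where $R\geq0$ is the total ramification over points other than the $w_c$. Therefore $(q-3)(e-1)+R\leq0$, and $R=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{one}]
In characteristic zero, the finite \'etale covers of a variety are unchanged by an extension of algebraically closed ground fields \cite[XIII, 4.6]{SGA}. By Lemmas \ref{const} and \ref{unram}, $\pi$ therefore has coefficients in $k$ after a M\"obius transformation of $X$. In this new coordinate, the $\alpha_i$ and the $z_a$ with $a\in S$ lie in $\mathbb P^1(k)$, because their images under $\pi$ do.

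So for distinct $a,b\in S$ the cross-ratios $u_{1a}u_{jb}/(u_{1b}u_{ja})$ lie in $k$. Their product over $j$ is $\pm(u_{1a}/u_{1b})^n$. Hence $d(P_a,P_b)=o(m)$, which contradicts the definition of $m$.
\end{proof}

\section{Counting the Solutions}

\begin{proof}[Proof of Theorem \ref{main}]
If the bound fails, there is a sequence of forms as in Section \ref{layers}, with $s\geq1$ and $N=r+s+2\leq n+1$. The vectors $\mathbf v_a$ lie in a space of dimension $r+s$, so they satisfy two independent relations. This contradicts Proposition \ref{one}. The forms \eqref{example} attain the bound.
\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
Suppose that there is a sequence as in Section \ref{layers}, with $s=0$ and $N=n+5$. Number the roots so that $|\alpha_1-\alpha_2|$ is the least distance between two of them. Let $I$ be the set of indices $a$ with
$$\lim\frac1{m_a}\log\Bigl|\frac{\alpha_1-z_a}{\alpha_2-z_a}\Bigr|\neq0 .$$
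By \eqref{factor}, this limit is a non-zero linear form in $\mathbf v_a$. So the $\mathbf v_a$ with $a\notin I$ lie in a space of dimension $n-1$. By Proposition \ref{one} there are at most $n$ of them.

If $a\in I$, then $z_a$ is within $o(|\alpha_1-\alpha_2|)$ of $\alpha_1$ or $\alpha_2$. Hence $|\alpha_i-z_a|\asymp|\alpha_i-\alpha_1|$ for $i\geq3$. So the differences between the last $n-2$ coordinates of $\phi_a$ are fixed multiples of $\epsilon_a$, and these $\mathbf v_a$ lie in a space of dimension $3$. As $5\leq n+1$, Proposition \ref{one} gives $|I|\leq4$. Thus $N\leq n+4$, a contradiction.
\end{proof}

\begin{thebibliography}{99}

\bibitem{A1} S. Akhtari, \emph{Representation of unity by binary forms}, Trans. Amer. Math. Soc. 364 (2012); arXiv:1011.4507.

\bibitem{A2} S. Akhtari, \emph{Representation of small integers by binary forms}, Q. J. Math. 66 (2015); arXiv:1508.03602.

\bibitem{BG} E. Bombieri and W. Gubler, \emph{Heights in Diophantine Geometry}, Cambridge Univ. Press, 2006.

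\bibitem{BMZ} E. Bombieri, D. Masser and U. Zannier, \emph{Intersecting a curve with algebraic subgroups of multiplicative groups}, Int. Math. Res. Not. (1999), 1119--1140.

\bibitem{BS} E. Bombieri and W. M. Schmidt, \emph{On Thue's equation}, Invent. Math. 88 (1987), 69--81.

\bibitem{Ch} G. V. Chudnovsky, \emph{The number of solutions of Thue equations of large discriminant}, arXiv:2612.21151 (2026).

\bibitem{Dl} P. Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971), 5--57.

\bibitem{De} B. Delone, \emph{\"Uber die Darstellung der Zahlen durch die bin\"aren kubischen Formen von negativer Diskriminante}, Math. Z. 31 (1930), 1--26.

\bibitem{Ev} J.-H. Evertse, \emph{An explicit version of Faltings' Product Theorem and an improvement of Roth's lemma}, Acta Arith. 73 (1995), 215--248.

\bibitem{EG} J.-H. Evertse and K. Gy\H{o}ry, \emph{Thue inequalities with a small number of solutions}, in: The Mathematical Heritage of C. F. Gauss, World Scientific, 1991, 204--224.

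\bibitem{Fa} G. Faltings, \emph{Diophantine approximation on abelian varieties}, Ann. of Math. 133 (1991), 549--576.

\bibitem{SGA} A. Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA 1)}, Lecture Notes in Math. 224, Springer, 1971.

\bibitem{Ha} P. Habegger, \emph{On the bounded height conjecture}, Int. Math. Res. Not. (2009), 860--886.

\bibitem{Ko} E. R. Kolchin, \emph{Differential Algebra and Algebraic Groups}, Academic Press, 1973.

\bibitem{Na} T. Nagell, \emph{Darstellung ganzer Zahlen durch bin\"are kubische Formen mit negativer Diskriminante}, Math. Z. 28 (1928), 10--29.

\bibitem{Re} G. R\'emond, \emph{In\'egalit\'e de Vojta g\'en\'eralis\'ee}, Bull. Soc. Math. France 133 (2005), 459--495.

\bibitem{Sk} Th. Skolem, \emph{Ein Verfahren zur Behandlung gewisser exponentialer Gleichungen und diophantischer Gleichungen}, 8. Skand. Mat.-Kongr., Stockholm, 1934, 163--188.

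\bibitem{St} C. L. Stewart, \emph{On the number of solutions of polynomial congruences and Thue equations}, J. Amer. Math. Soc. 4 (1991), 793--835.

\bibitem{Sto} M. Stoll, \emph{Independence of rational points on twists of a given curve}, Compos. Math. 142 (2006), 1201--1214.

\bibitem{Vo} P. Vojta, \emph{Siegel's theorem in the compact case}, Ann. of Math. 133 (1991), 509--548.

\end{thebibliography}

\end{document}
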